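\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cI{\mathcal{I}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\one{\mathbf{1}}

\begin{document}

\title[The product formula and differences]{The product formula and the difference-product problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of Xue's difference-product/division estimates and of Xue's form of the Balog--Wooley decomposition. The first proof uses no incidence theorem, higher energy or spectral method. It runs Solymosi's slope argument at a suitable place of a number field, and it yields a stronger result: for every finite $A\subseteq\bR$,
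\[
\max\{|A-A|,|AA|\}\gtrsim |A|^{4/3},\qquad \max\{|A-A|,|A/A|\}\gtrsim |A|^{4/3}.
\]
The second proof obtains $A=B\sqcup C$ with $\max\{E^+(B),E^\times(C)\}\lesssim |A|^{3-3/11}$ from a single choice of a maximal subset.
\end{abstract}

\maketitle

\section{Introduction}

A set of algebraic numbers can be measured by many absolute values, and these are tied together by the product formula. Let $K$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value that extends the usual or a $p$-adic absolute value of $\bQ$, and put $w_v=[K_v:\bQ_v]/[K:\bQ]$. An archimedean place comes from an embedding of $K$ in $\bC$, and the weights $w_v$ of these places sum to $1$. The other places are called finite, and they are ultrametric.

\begin{theorem}[Product formula, see {\cite[Chapter 1]{BG}}]\label{thm_PF}
If $a\in K^\times$, then $|a|_v=1$ for all but finitely many $v$, and $\sum_v w_v\log|a|_v=0$.
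\end{theorem}

We will use this formula to link two elementary estimates. Say that $B$ \emph{dominates} $C$ at $v$ if
\[
|b-c|_v>|c|_v\qquad\text{for all } b\in B,\ c\in C.
\]
The first estimate says that Solymosi's bound for sums \cite{Sol09} holds for the differences of such a pair. All logarithms are to base $2$.

\begin{theorem}\label{thm_slopes}
Let $B,C\subseteq K^\times$ be finite and non-empty. If $B$ dominates $C$ at some place, then
\[
|B-C|^2\min\{|BC|,|B/C|\}\geq \frac{|B|^2|C|^2}{10\log(2|C|)}.
\]
\end{theorem}

The second says that a separated set of vectors has a nearly maximal sumset if each coordinate is nearly constant. We write $t_+=\max\{t,0\}$.

\begin{theorem}\label{thm_sparse}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $V$ be a finite set, and let $\varepsilon_v\geq0$ satisfy $\sum_{v\in V}\varepsilon_v\leq1$. Let $\Omega\subseteq\bR^V$ be a finite non-empty set such that
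\begin{enumerate}
\item[(i)] for each $v$, at most $\eta|\Omega|$ points $x\in\Omega$ have $|x_v|>\varepsilon_v$;
\item[(ii)] $\sum_v(|x_v-y_v|-8\varepsilon_v)_+\geq 1/8$ for all distinct $x,y\in\Omega$.
\end{enumerate}
Then both $|\Omega+\Omega|$ and $|\Omega-\Omega|$ are at least $|\Omega|^{2-\delta}$.
\end{theorem}

\medskip

We turn to the applications. Erd\H{o}s and Szemer\'edi \cite{ES} asked how small $\max\{|A+A|,|AA|\}$ can be. For real sets, Solymosi \cite{Sol09} reached the exponent $4/3$ by adding points on neighbouring lines through the origin. The true exponent over $\bR$ is now known to be less than $2$ \cite{BSSZ}; see \cite{JS} for recent bounds on both sides.

Differences of such points do not stay between the two lines. For this reason the estimates
\[
\max\{|A-A|,|AA|\}\gtrsim|A|^{1+\kappa},\qquad \max\{|A-A|,|A/A|\}\gtrsim|A|^{1+\rho}
\]
have been approached through the Szemer\'edi--Trotter theorem. Here $\lesssim$ and $\gtrsim$ hide a constant and a fixed power of the logarithm of the sizes of the sets. Solymosi \cite{Sol05} obtained $\kappa=\rho=3/11$. The pair $(\kappa,\rho)$ was raised to $(11/39,9/31)$ by Konyagin and Rudnev \cite{KR}, to $(7/24,3/10)$ by Shakan \cite{Sha}, and to
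\[
(105/347,\,15/49)=(0.302\ldots,\,0.306\ldots)
\]
by Xue \cite[Theorem 1.7]{Xue}. Xue's proof combines two incidence estimates, a decomposition for the third energy, Shakan's decomposition, and higher energy inequalities, one of which comes from Shkredov's spectral method. Inequalities of the last kind have since been sharpened by further arguments \cite{Blo,Zhi}. We need none of these tools, and we obtain $\kappa=\rho=1/3$, which to our knowledge is new.

\begin{theorem}\label{thm_difference}
Let $0<\delta<1$, let $A\subseteq\bR$ be finite with $|A|\geq2$, and put $M=\min\{|AA|,|A/A|\}$. Then
\[
|A-A|^2M\gg_\delta\frac{|A|^4}{\log|A|}\qquad\text{or}\qquad M\gg_\delta|A|^{2-\delta}.
\]
In particular, the choice $\delta=2/3$ gives
\[
\max\{|A-A|,|AA|\},\ \max\{|A-A|,|A/A|\}\ \gg\ \frac{|A|^{4/3}}{(\log|A|)^{1/3}}.
\]
\end{theorem}

The proof is a dichotomy. We move $A$ into a number field. If one large subset of $A$ dominates another at some place, then Theorem \ref{thm_slopes} applies. Otherwise $A$ is concentrated at every place, and Theorem \ref{thm_sparse} applies to its logarithmic image. The product formula supplies condition (ii).

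Several of the ideas are borrowed. Theorem \ref{thm_slopes} combines the argument of \cite{Sol09} with the nearest-neighbour discs of \cite{SolC}. Its closest predecessor is the treatment of sums of complex numbers in \cite{KR}, and ultrametric geometry was used for sums and products in \cite{BJ}. The principle that rare primes force many products appears in \cite{HRSZ} for integers with few prime factors. A related use of entropy conditioned on a sum, in fixed number fields, is in \cite{ZZW}. Our verification of (ii) follows Zagier's use of auxiliary polynomials \cite{Zag}.

\medskip

The other main result of \cite{Xue} concerns energies. Let $E^+(A)$ and $E^\times(A)$ count the solutions in $A$ of $a_1+a_2=a_3+a_4$ and $a_1a_2=a_3a_4$, respectively. Balog and Wooley \cite{BW} proved the next theorem with $2/33$ in place of $3/11$. The saving was increased to $1/5$ in \cite{KS}, to $1/4$ in \cite{RSS}, to $7/26$ in \cite{Sha}, and to $3/11$ in \cite[Theorem 1.8]{Xue}.

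\begin{theorem}[Xue]\label{thm_BW}
Every finite set $A\subseteq\bR$ has a partition $A=B\sqcup C$ with
\[
\max\{E^+(B),\,E^\times(C)\}\lesssim|A|^{3-3/11}.
\]
\end{theorem}

Here we keep Xue's idea of counting incidences with a restricted set of slopes. The third energy, the selection of popular abscissae and ordinates, and the iteration are replaced by one maximal choice of $B$.

Theorems \ref{thm_slopes} and \ref{thm_sparse} are proved in Section 2, and Theorem \ref{thm_difference} in Section 3. Section 4 proves Theorem \ref{thm_BW} and is independent of them. Section 5 recovers the two asymmetric estimates of \cite{Xue}. We write $r_{B\circ C}(x)$ for the number of pairs $(b,c)\in B\times C$ with $b\circ c=x$.

\section{Two elementary estimates}

\begin{proof}[Proof of Theorem \ref{thm_slopes}]
Let $B$ dominate $C$ at $v$. For $z\in K^\times$, put $B_z=\{b\in B: zb\in B\}$ and $C_z=\{c\in C: zc\in C\}$. The sum $\sum_z|B_z||C_z|$ counts the solutions of $b'c=bc'$, or equivalently of $b/c=b'/c'$. By the Cauchy--Schwarz inequality, it is at least $|B|^2|C|^2/\min\{|BC|,|B/C|\}$. At most $\log(2|C|)$ of the classes $Z=\{z: 2^j\leq|C_z|<2^{j+1}\}$ are non-empty, so it suffices to prove for each of them that
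\begin{equation}\label{eq_class}
\sum_{z\in Z}|B_z||C_z|\leq10|B-C|^2.
\end{equation}

If $|Z|=1$, this follows from $|B|,|C|\leq|B-C|$. Otherwise, for each $z\in Z$ choose $z'\in Z\setminus\{z\}$ with $|z-z'|_v$ minimal. Consider the map
\[
(z,b,c)\longmapsto(b-c,\ zb-z'c)\in(B-C)^2\qquad(z\in Z,\ b\in B_z,\ c\in C_{z'}).
\]
Its domain has at least $\frac12\sum_{z\in Z}|B_z||C_z|$ elements. Since $z\neq z'$, the image point and $z$ together determine $b$ and $c$. By domination, the slope $\sigma=(zb-z'c)/(b-c)$ of the image point satisfies
\[
|\sigma-z|_v=\frac{|c|_v}{|b-c|_v}\,|z-z'|_v<|z-z'|_v.
\]
So if distinct $z_1,z_2$ give the same image point, then
\[
|z_1-z_2|_v>\max\{|\sigma-z_1|_v,\,|\sigma-z_2|_v\}.
\]
At a finite place this is impossible. In $\bC$ it forces $z_1$ and $z_2$ to subtend an angle greater than $\pi/3$ at $\sigma$. Hence each point has at most five preimages, and \eqref{eq_class} follows.
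\end{proof}

In the next proof $H$ denotes Shannon entropy, and $h(p)$ is the entropy of the indicator of an event of probability $p$. We use the bound $h(p)\geq2p(1-p)$, and the bounds $p\log(1/p)\leq h(p)\leq2p\log(1/p)$ for $p\leq1/2$.

\begin{proof}[Proof of Theorem \ref{thm_sparse}]
Let $X,X'$ be independent uniform points of $\Omega$. Fix a sign and put $S=X\pm X'$. Given a partition of $\Omega$, let $N,N'$ be the cells containing $X,X'$. Choose a partition that maximizes
\[
\delta H(N)-H(N,N'\mid S).
\]
The trivial partition shows that the maximum is non-negative. If all cells are singletons, we are done, because then
\[
2\log|\Omega|=H(S)+H(X,X'\mid S)\leq\log|\Omega\pm\Omega|+\delta\log|\Omega|.
\]
Suppose therefore that $\mu=\bP(|N|>1)$ is positive. For $v\in V$ and $\theta\in\bR$, write $I=\one_{X_v>\theta}$ and $I'=\one_{X'_v>\theta}$. We compare the finite quantities
\[
\Psi=\sum_v\int_\bR H(I\mid N)\,d\theta,\qquad
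\Phi=\sum_v\int_{|\theta|>4\varepsilon_v}H(I\mid S,N,N')\,d\theta.
\]

First we bound $\Phi$ from below. Cutting every cell according to whether $x_v>\theta$ does not improve the partition. By the chain rule and symmetry, this gives
\[
\delta H(I\mid N)\leq H(I,I'\mid S,N,N')\leq2H(I\mid S,N,N').
\]
Thus $\Phi\geq\delta\Psi^*/2$, where $\Psi^*$ is the part of $\Psi$ with $|\theta|>4\varepsilon_v$. Let $Y$ be a uniform point of $N$, independent of $X$ given $N$. As $h(p)\geq2p(1-p)$, the entropy $H(I\mid N)$ is at least the probability that $\theta$ lies strictly between $X_v$ and $Y_v$. So (ii) gives $\Psi^*\geq\bP(X\neq Y)/8\geq\mu/16$. Also $H(I\mid N)\leq\mu$, whence $\Psi-\Psi^*\leq8\mu\leq128\Psi^*$. Therefore
\begin{equation}\label{eq_lower}
\Phi\geq\delta\Psi/258>0.
\end{equation}

Next we bound $\Phi$ from above. Put $\alpha=\sqrt\eta$, which we may assume is at most $1/2$. Fix $v$ and write $\varepsilon=\varepsilon_v$. For cells $Q,Q'$, let $U,U'$ be the $v$-th coordinates of independent uniform points of $Q,Q'$. Put $T=U\pm U'$ and
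\[
\psi(Q)=\int_\bR H(\one_{U>\theta})\,d\theta,\qquad
J(Q,Q')=\int_{|\theta|>4\varepsilon}H(\one_{U>\theta}\mid T)\,d\theta.
\]
The $v$-th term of $\Psi$ equals $\bE\psi(N)$, and that of $\Phi$ is at most $\bE J(N,N')$.

Given $T$, the variable $U$ is a translate of $\mp U'$. So $\int_\bR H(\one_{U>\theta}\mid T)\,d\theta$ does not change when $\one_{U>\theta}$ is replaced by $\one_{U'>\theta}$, and hence
\[
J(Q,Q')\leq\min\{\psi(Q),\psi(Q')\}.
\]
Call $Q$ \emph{bad} if $\bP(|U|>\varepsilon)>\alpha$. By (i), the cell $N$ is bad with probability at most $\alpha$. When one cell is bad, we bound $J$ by $\psi$ of the other cell. Since $N$ and $N'$ are independent, such pairs contribute at most $2\alpha\,\bE\psi(N)$ to $\bE J(N,N')$.

Now let neither cell be bad. Let $F_\theta$ be the event $U>\theta$ if $\theta>\varepsilon$, and the event $U\leq\theta$ if $\theta<-\varepsilon$. Put $p(\theta)=\bP(F_\theta)\leq\alpha$, and define $p'(\theta)$ likewise from $U'$. Let $|\theta|>4\varepsilon$. If $F_\theta$ holds and $|T|\leq|\theta|/2$, then $|U'|>\varepsilon$. By independence, this happens with probability at most $\alpha p(\theta)$. Splitting $F_\theta$ according to whether $|T|\leq|\theta|/2$, we get
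\begin{align*}
H(\one_{U>\theta}\mid T)&\leq h(\alpha p(\theta))+\bP(|T|>|\theta|/2)\\
&\leq h(\alpha p(\theta))+(p+p')(\theta/4)+(p+p')(-\theta/4).
\end{align*}
For $p\leq\alpha$ we have $h(\alpha p)\leq2\alpha\log(2/\alpha)h(p)$ and $p\leq h(p)/\log(1/\alpha)$. Since $\int_{|\theta|>\varepsilon}h(p(\theta))\,d\theta\leq\psi(Q)$, integration gives
\[
J(Q,Q')\ll\frac{\psi(Q)+\psi(Q')}{\log(1/\alpha)}.
\]
Averaging over the cells and summing over $v$, we obtain $\Phi\ll\Psi/\log(1/\alpha)$ with an absolute constant. This contradicts \eqref{eq_lower} when $\eta$ is small in terms of $\delta$.
\end{proof}

\section{The difference-product/division problems}

We will apply the product formula to values of
\[
f(s)=\frac{(s-1)^2(s^2-s+1)}{s^2}=s^2-3s+4-3s^{-1}+s^{-2}.
\]

\begin{lemma}\label{lem_f}
There is an absolute constant $\gamma>0$ such that $|f(s)|\leq4/5$ for all $s\in\bC^\times$ with $\max\{|s-1|,|s^{-1}-1|\}\leq1+\gamma$.
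\end{lemma}

\begin{proof}
By compactness, it suffices to prove $|f|\leq3/4$ on the region with $\gamma=0$. By the maximum principle and the identity $f(s)=f(1/s)$, we may assume that $|s-1|=1$ and $1\leq|s|\leq2$. Then $(s-1)^{-1}=\bar s-1$ and $s+\bar s=|s|^2$, so $s^2-s+1=(s-1)(|s|^2-1)$. Thus $|f(s)|=1-|s|^{-2}\leq3/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_difference}]
We may assume that $0\notin A$. Put $n=|A|$. The real number
\[
\Delta=\prod_{a\in A}a\prod_{\substack{a,b\in A\\ a\neq b}}(a-b)(a^2-ab+b^2)
\]
is non-zero. By the Nullstellensatz, the quotient of the ring $\bQ[A,\Delta^{-1}]$ by a maximal ideal is a number field $K$. Passing to the image of $A$ in $K$ keeps $\Delta$ non-zero and does not increase $|A-A|$, $|AA|$ or $|A/A|$. So we may assume that $A\subseteq K^\times$, that $|A|=n$, and that $f(a/b)\neq0$ for distinct $a,b\in A$.

Let $\beta>0$ be small in terms of $\delta$. Call a subset of $A$ \emph{large} if it has at least $\beta n$ elements. If one large set dominates another at some place, then Theorem \ref{thm_slopes} gives $|A-A|^2M\gg\beta^4n^4/\log n$. Assume from now on that this does not happen. The constants in $O(\cdot)$ below are absolute.

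We first show that $A$ is concentrated at each place $v$. Let $\lambda_v$ be the least number for which $\{a\in A:|a|_v\leq\lambda_v\}$ is large. This set is dominated by $\{a\in A:|a|_v>\lambda_v\}$ if $v$ is finite, and by $\{a\in A:|a|_v>2\lambda_v\}$ if $v$ is archimedean. So all but at most $2\beta n$ elements satisfy
\[
|a|_v=\lambda_v\quad(v\text{ finite}),\qquad \lambda_v\leq|a|_v\leq2\lambda_v\quad(v\text{ archimedean}).
\]
For finite $v$, call these elements \emph{regular} at $v$. For archimedean $v$, cut the annulus into $O(1)$ pieces of diameter at most $\gamma\lambda_v/3$, and call an element \emph{regular} at $v$ if it lies in a piece that contains a large subset of $A$. In both cases only $O(\beta n)$ elements are irregular at $v$. If $a,b$ are regular at an archimedean place $v$, then
\begin{equation}\label{eq_close}
|a-b|_v\leq(1+\gamma)|b|_v.
\end{equation}
Indeed, otherwise all $a'$ in the piece of $a$ and $b'$ in the piece of $b$ would satisfy $|a'-b'|_v>|b|_v+\gamma\lambda_v/3\geq|b'|_v$, and one large set would dominate another.

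By Markov's inequality, there is $A'\subseteq A$ with $|A'|\geq n/2$ such that, for each $a\in A'$, the archimedean places where $a$ is irregular have total weight $O(\beta)$. Define
\[
x(a)_v=w_v\log(|a|_v/\lambda_v),\qquad
\varepsilon_v=\begin{cases}w_v,& v\text{ archimedean},\\ 0,& v\text{ finite}.\end{cases}
\]
All these numbers vanish outside a finite set $V$ of places. We check that Theorem \ref{thm_sparse} applies to $\Omega=x(A')\subseteq\bR^V$.

Take distinct $a,b\in A'$. Put $s=a/b$ and $d_v=|x(a)_v-x(b)_v|=w_v\big|\log|s|_v\big|$. The coefficients of $f$ are integers whose absolute values sum to $12<2^4$. So at every place
\[
w_v\log|f(s)|_v\leq2d_v+4\varepsilon_v\leq2(d_v-8\varepsilon_v)_++20\varepsilon_v.
\]
The archimedean places where both $a$ and $b$ are regular have total weight $1-O(\beta)$. At these places we use instead the bound $|f(s)|_v\leq4/5$, which follows from \eqref{eq_close} and Lemma \ref{lem_f}. The product formula now gives
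\[
0=\sum_vw_v\log|f(s)|_v\leq2\sum_{v\in V}(d_v-8\varepsilon_v)_+-\log(5/4)+O(\beta).
\]
Since $\log(5/4)>1/4$, condition (ii) holds for small $\beta$, and $x$ is injective on $A'$. Condition (i) also holds for small $\beta$, because $|x(a)_v|\leq\varepsilon_v$ whenever $a$ is regular at $v$.

Finally, $x(a)+x(b)$ is determined by $ab$, and $x(a)-x(b)$ by $a/b$. Hence
\[
M\geq\min\{|\Omega+\Omega|,|\Omega-\Omega|\}\geq(n/2)^{2-\delta}.\qedhere
\]
\end{proof}

\section{The Balog--Wooley decomposition}

The Szemer\'edi--Trotter theorem \cite{ST} states that finite sets $\cP$ of points and $\cL$ of lines in $\bR^2$ have $\cI(\cP,\cL)\ll|\cP|^{2/3}|\cL|^{2/3}+|\cP|+|\cL|$ incidences. For a grid it gives
\begin{equation}\label{eq_ST}
\cI(P\times P,\cL)\ll|P|^{4/3}|\cL|^{2/3}+|\cL|,
\end{equation}
where for $|\cL|<|P|$ one uses the trivial bound $|P||\cL|$ instead. It follows that
\begin{equation}\label{eq_rich}
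\#\{\text{lines with at least } j\text{ points of }P\times P\}\ll|P|^4/j^3\qquad(j>1).
\end{equation}
Indeed, this comes from \eqref{eq_ST} for large $j$, and from counting pairs of points for bounded $j$.

The following lemma is a form of Xue's incidence estimate. The same interpolation as in our proof is used by Jia and Shen \cite[Lemma 5]{JS}.

\begin{lemma}\label{lem_grid}
Let $n\geq2$, and let $B,P,Z\subseteq\bR$ be finite with $|B|\leq n$ and $|Z|\leq n^2$. Let $g(z)$ count the solutions of $b'+p'=z(b+p)$ with $b,b'\in B$ and $p,p'\in P$. List $Z$ so that $g(z_1)\geq g(z_2)\geq\cdots$. Then
\[
g(z_k)\ll\big(k^{-1/2}n^{5/3}|P|^{4/3}+n^2\big)\log n.
\]
\end{lemma}

\begin{proof}
The equation says that $(p,p')$ lies on the line of slope $z$ through $(-b,-b')$. Let $\cL_j$ consist of the lines with slope in $\{z_1,\ldots,z_k\}$ that contain at least $j$ points of $(-B)\times(-B)$. Parallel lines are disjoint, so $|\cL_j|\leq kn^2/j$. Also $|\cL_j|\ll n^4/j^3$, by \eqref{eq_rich} for $j>1$ and by $k\leq n^2$ for $j=1$. Taking these bounds to the powers $3/4$ and $1/4$ gives $|\cL_j|\ll k^{3/4}n^{5/2}j^{-3/2}$. By \eqref{eq_ST},
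\[
k\,g(z_k)\leq\sum_{j\leq n}\cI(P\times P,\cL_j)\ll\sum_{j\leq n}\frac{k^{1/2}n^{5/3}|P|^{4/3}+kn^2}{j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_BW}]
We may assume that $n=|A|$ is large. We may also assume that $0\notin A$, since adding $0$ to $C$ changes $E^\times(C)$ by $O(n^2)$. Put $m=n^{19/11}$. Let $B\subseteq A$ be maximal under inclusion subject to
\[
E^+(B)\leq m|B|,
\]
and let $C=A\setminus B$. Then $E^+(B)\leq n^{30/11}$, and it remains to bound $E^\times(C)$.

By maximality, adjoining any $c\in C$ to $B$ creates more than $m$ new additive quadruples. At most $6n$ of them use $c$ more than once, and the others number $4\sum_{b\in B}r_{B-B}(c-b)$. Hence
\[
\sum_{b\in B}r_{B-B}(c-b)\geq m/5.
\]
Terms smaller than $t_0=m/(10n)$ contribute at most $m/10$. For $t=2^it_0\leq n$ with $i\geq0$, put $P_t=\{x:t\leq r_{B-B}(x)<2t\}$. By pigeonholing, $C$ splits into $O(\log n)$ sets $C_t$ such that $r_{B+P_t}(c)\gtrsim m/t$ for all $c\in C_t$. Moreover, $|P_t|\leq E^+(B)/t^2\leq mn/t^2$.

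Apply Lemma \ref{lem_grid} with $P=P_t$ and $Z=C_t/C_t$. Since $g(z)\gtrsim(m/t)^2r_{C_t/C_t}(z)$, for each $k$ we have
\[
r_{C_t/C_t}(z_k)\lesssim(t/m)^2\max\{k^{-1/2}n^{5/3}|P_t|^{4/3},\ n^2\}.
\]
We sum the squares, using $\sum_zr_{C_t/C_t}(z)\leq n^2$ for those $k$ where the maximum is $n^2$. As $t_0\leq t\leq n$, this gives
\begin{align*}
E^\times(C_t)&\lesssim(t/m)^4n^{10/3}|P_t|^{8/3}+(t/m)^2n^4\\
&\leq n^6(mt_0)^{-4/3}+n^6m^{-2}\ll n^{30/11}.
\end{align*}
Finally, $r_{C/C}=\sum_{t,u}r_{C_t/C_u}$, and the Cauchy--Schwarz inequality gives
\[
\|r_{C_t/C_u}\|_2^2=\sum_zr_{C_t/C_t}(z)\,r_{C_u/C_u}(z)\lesssim n^{30/11}.
\]
By the triangle inequality, $E^\times(C)=\|r_{C/C}\|_2^2\lesssim n^{30/11}$.
\end{proof}

\section{Remarks on the asymmetric estimates}

The counting in Lemma \ref{lem_grid} also recovers the two asymmetric estimates of \cite{Xue}. Let $A_1,A_2,A_3\subseteq\bR$ have sizes $1\leq n_1\leq n_2\leq n_3$.

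Take $B=A_1$, $P=A_2$ and $n=\max\{n_1,2\}$ in the lemma. Summing the squares gives
\[
\sum_{z\in Z}g(z)^2\lesssim n_1^{10/3}n_2^{8/3}
\]
for $|Z|\leq n_1^2$, and hence for $|Z|\lesssim n_1^2$ after splitting $Z$. This implies \cite[Theorem 1.3]{Xue}.

Next let $T^o$ count the collinear triples of distinct points $u_i\in A_i\times A_i$. Let $\cL_j$ consist of the lines spanned by at least $j$ pairs $(u_1,u_2)$ with $u_1\neq u_2$. Then $\sum_j|\cL_j|\leq n_1^2n_2^2$, and we claim that
\[
|\cL_j|\ll n_1^{3/2}n_2^{5/2}j^{-3/2}.
\]
For $j\leq n_2/n_1$ this follows from $|\cL_j|\leq n_1^2n_2^2/j$. For larger $j$ it follows from \eqref{eq_rich}, because each line in $\cL_j$ has at least $(jn_1/n_2)^{1/2}$ points of the first grid or at least $(jn_2/n_1)^{1/2}$ points of the second. By \eqref{eq_ST},
\[
T^o\leq\sum_{j\leq n_1n_2}\cI(A_3\times A_3,\cL_j)\lesssim n_1n_2^{5/3}n_3^{4/3},
\]
which is the bound for collinear triples in \cite[Theorem 1.2]{Xue}.

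\end{document}
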